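# A Dichotomy for Real Holant Problems on Every Finite Domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every finite domain and every finite set $\mathcal F$ of real algebraic signatures, $\mathrm{Holant}(\mathcal F)$ is either computable in polynomial time or #P-hard. The signatures need not be symmetric, and no auxiliary signatures are assumed. The tractable sets are those whose gadgets all satisfy one polynomial identity. Equivalently, a certain orthogonal matrix exists, so the criterion is decidable. The dichotomy also holds for complex signature sets that are closed under conjugation.

## 1. Introduction

A *signature* of arity $r$ on the domain $[q]$ is a function $f:[q]^r\to\mathbb C$. An instance of $\mathrm{Holant}(\mathcal F)$ is a graph, possibly with loops and parallel edges. Each vertex $v$ carries a signature $f_v\in\mathcal F$ and an ordering of its incident edges. The task is to compute
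$$Z=\sum_{\sigma:E\to[q]}\ \prod_v f_v(\sigma|_{E(v)}).$$
A *gadget* is such a graph with dangling edges, and it defines a signature on those edges. All weights are algebraic, and all reductions are polynomial-time Turing reductions.

### Previous results

**The Boolean domain.** Shao and Cai [SC] proved the dichotomy for real signatures, following the nonnegative case of Lin and Wang [LW]. It was recently extended to conjugation-closed sets by Guan, Shao and Tang [GST], and to all complex sets by Liu, Meng and Wang [LMW].

**Counting CSP.** This is the special case in which all equality signatures are present. It is classified on every finite domain by Bulatov [Bu], Dyer and Richerby [DR], and Cai and Chen [CC]. Liu and Meng [LM] proved that the Cai–Chen criterion is decidable.

**Holant problems with $q>2$.** Here much less was known. Cai, Guo and Williams [CGW] treated one symmetric ternary signature invariant under all permutations of the domain. The other dichotomies known to us concern $\mathrm{Holant}^*$, where all unary signatures are free, and they assume symmetric signatures:

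- For $q=3$, Cai, Lu and Xia [CLX] treated one ternary signature. Cai and Ihm treated real sets [CI1] and then complex sets [CI2].
- For $q=4$, Liu, Fan and Cai [LFC] treated one $\{0,1\}$-valued ternary signature. Li [Li] treated one real ternary signature.

### New results

Divide the dangling edges of a gadget into three possibly empty groups, called *parties*. Its signature is then a vector $\psi\in A\otimes B\otimes C$ in a product of complex Hilbert spaces. For a set $S$ of edges, the *marginal* $\rho_S$ is the partial trace of $|\psi\rangle\langle\psi|$ over the other edges. Letting each marginal act as the identity on the remaining parties, put
$$M(\psi)=\rho_B\,\rho_{AB}\,\rho_{AC}\,\rho_C .$$
We call $\psi$ **balanced** if $M(\psi)$ is Hermitian.

We call $\psi$ a **triangle sum** if
$$\psi=\sum_x\alpha_x\otimes\beta_x\otimes\gamma_x,\qquad \alpha_x\in A'_x\otimes B'_x,\quad \beta_x\in B''_x\otimes C'_x,\quad \gamma_x\in A''_x\otimes C''_x. \tag{1}$$
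Here the spaces $A_x=A_x'\otimes A_x''$ are isometrically embedded as mutually orthogonal subspaces of $A$, and likewise for $B$ and $C$. We always shrink the spaces so that $\alpha_x,\beta_x,\gamma_x$ are invertible as matrices. The zero vector is the empty sum. These vectors are the "sums of triangle states" of Zou et al. [ZSSMZ].

Finally, consider the domain $[q]^{16}$, with elements $(x_1,\dots,x_8,y_1,\dots,y_8)$. For a signature $f$ on $[q]$, let $\hat f$ be the signature of the same arity on $[q]^{16}$ that multiplies the values of $f$ in the sixteen coordinates. For $\pi\in S_8$, let $v_\pi$ be the unary signature that equals $1$ if $y_j=x_{\pi(j)}$ for all $j$, and $0$ otherwise.

**Theorem 1.** *Let $q\ge1$, and let $\mathcal F$ be a finite set of real algebraic signatures on $[q]$. The following are equivalent.*

*(a) Every gadget of $\mathcal F$ is a triangle sum, for every division into three parties.*

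*(b) Every gadget of $\mathcal F$ is balanced, for every division into three parties.*

*(c) There is a real orthogonal matrix $Q$ of order $q^{16}$ such that $Q^{\otimes r}\hat f=\hat f$ for every $f\in\mathcal F$, where $r$ is the arity of $f$, and*
$$Qv_{(2367)}=v_{(2367)},\qquad Qv_{(1278)}=v_{(1256)},\qquad Qv_{(3456)}=v_{(3478)}.$$

*If these conditions hold, $\mathrm{Holant}(\mathcal F)$ is computable in polynomial time. Otherwise it is #P-hard. The conditions are decidable from $\mathcal F$.*

**Theorem 2.** *Let $\mathcal F$ be a set of complex signatures on $[q]$ that is closed under conjugation, has bounded arity, and takes values in one number field. It may be infinite, in which case the signatures are written out in the input. Then (a) and (b) are equivalent. If they hold, $\mathrm{Holant}(\mathcal F)$ is computable in polynomial time. Otherwise $\mathrm{Holant}(\mathcal F_0)$ is #P-hard for some finite $\mathcal F_0\subseteq\mathcal F$.*

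Theorem 2 includes real $\mathrm{Holant}^*$ on every domain, with unary weights from a fixed number field. The next corollary extends Li's theorem to all domains and arities, and it needs no unary signatures for hardness.

**Corollary 3.** *Let $f$ be a real algebraic symmetric signature of arity $r\ge3$ on $[q]$. If $f=\sum_x w_x^{\otimes r}$ for vectors $w_x\in\mathbb C^q$ that are pairwise orthogonal in the Hermitian inner product, then $\mathrm{Holant}(f)$ is computable in polynomial time, even with free unary signatures. Otherwise $\mathrm{Holant}(f)$ is #P-hard.*

We do not classify complex sets that are not closed under conjugation, nor the restriction to planar graphs.

### Plan of the proof

The only hardness theorem we use is that of Bulatov and Grohe. Sections 2 and 3 call a signature set *tame* if no matrix that is hard by their theorem can be extracted from it using four kinds of reductions. Section 4 shows that every gadget of a tame set is a triangle sum. The key point is that an imperfect correlation between two parties would generate a continuous group, whose representations yield a hard matrix.

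The algorithm is an induction on dimension. If the space carried by an edge splits as a tensor product, we replace the edge by two edges. If it splits as a direct sum, we sum over the labels by a counting-CSP algorithm that calls the smaller problem as an oracle (Section 6). A space that splits in neither way can either be eliminated, or it carries a generalized Pauli group (Section 5). When only spaces of the last kind remain, all signatures are stabilizer states (Section 7).

The use of marginals continues the mating gadgets and orthogonality conditions of [SC]. The Pauli group plays the role of the Bell signatures there. We use no earlier Holant dichotomy.

## 2. Languages, registers and balance

### 2.1 Languages

The induction needs several kinds of edges.

A *sort* is a named copy $V$ of $\mathbb C^d$, $d\geq1$, with its standard inner product. We write $\bar V$ for its dual. A *space* is a tensor product of sorts and their duals. A *tensor* is a vector in a space, and its *legs* are the factors of that space. The conjugate $\bar f$ of a tensor has conjugate entries and dual legs. The *support* of a tensor on a set $S$ of legs is the range of $\rho_S$.

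A *language* consists of finitely many sorts and a conjugation-closed set of algebraic tensors on them. It is *bounded* if its arities are bounded and its entries lie in one number field.

A *network* joins pairs of legs of dual type. It may have dangling legs and bare wires. A *gadget* is the tensor of a network multiplied by an algebraic scalar. The problem $\mathrm{TN}(F)$ is to evaluate closed networks over the language $F$.

We identify $\mathrm{End}(H)$ with $H\otimes\bar H$ and give it the inner product $\operatorname{tr}(a^*b)$. Gadgets are closed under tensor products, composition, adjoints, transposes and partial traces. By regrouping legs, one tensor can be read in any of three ways:
$$\sum_i|a_i\rangle\langle b_i|\ \text{ on }\mathrm{End}(H),\qquad \sum_i a_i\otimes b_i^*\ \text{ on }H\otimes H,\qquad Y\mapsto\sum_i a_iYb_i^* . \tag{2}$$

Projectors are always orthogonal. The subspaces and decompositions used below are obtained from algebraic data by linear algebra, and we choose algebraic orthonormal bases for them.

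### 2.2 Balance

A language is *balanced* if all its gadgets are balanced for all divisions into three parties.

**Lemma 2.1.**

1. *$M(\psi\otimes\psi')=M(\psi)\otimes M(\psi')$.*
2. *If $J=J_A\otimes J_B\otimes J_C$ is a product of isometries, then $M(J\psi)=JM(\psi)J^*$.*
3. *If the vectors $\psi_x$ have mutually orthogonal supports on each party, then $M(\sum_x\psi_x)$ is the orthogonal direct sum of the $M(\psi_x)$.*
4. *If $\psi\otimes\bar\psi$ is balanced, so is $\psi$.*
5. *Every triangle sum is balanced.*

*Proof.* Parts 1–3 follow directly from the definition. In part 3 each marginal is the sum of the marginals of the $\psi_x$. The cross terms vanish because consecutive factors of $M$ share a party.

For part 4 let $\psi\neq0$. Then $\operatorname{tr}M(\psi)=\operatorname{tr}(XY)$, where
$$X=\operatorname{tr}_B(\rho_B^{1/2}\rho_{AB}\rho_B^{1/2}),\qquad Y=\operatorname{tr}_C(\rho_C^{1/2}\rho_{AC}\rho_C^{1/2}).$$
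Both operators are positive semidefinite with the same range as $\rho_A$, so $\operatorname{tr}M(\psi)>0$. Now take the partial trace of the Hermitian operator $M(\psi)\otimes\overline{M(\psi)}$ over its second factor.

For part 5, parts 1–3 reduce the claim to a unit vector $\psi$ shared by only two parties. If they are $A,B$, then $M=\rho_B|\psi\rangle\langle\psi|\rho_A$. This is Hermitian because $\rho_A\psi=\rho_B\psi$. The case $A,C$ is the same. If they are $B,C$, then $M=\rho_B^2\otimes\rho_C^2$. ∎

### 2.3 Registers

A **register** of a language $G$ is a nonempty family $(P_x)$ of nonzero, mutually orthogonal, algebraic projectors on a space, such that $\sum_xP_x\otimes P_x$ is a gadget. Composing copies of this gadget gives $\sum_xP_x^{\otimes k}$ for every $k\ge2$. Composing its two factors gives the case $k=1$.

Consider a network whose vertices carry either tensors of $G$ or symbols $P_z$. Here $z$ is a variable ranging over the index set of some register, and it may occur any number of times. Sum over some of the variables. The resulting tensor $g(x)$, as a function of the tuple $x$ of remaining variables, is a **controlled family**. If there are no dangling legs, it is a **controlled function**.

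Controlled families are closed under gadget operations, conjugation, and identification or summation of variables. A controlled family with no free variables is a gadget.

A nonnegative matrix is *block-rank-one* if any two rows with a common nonzero column are proportional. We call $G$ **block-rank-one** if the matrix $|\varphi(x,y)|$ is block-rank-one for every controlled function $\varphi$ and every division of its variables into tuples $x,y$.

**Theorem (Bulatov and Grohe [BG]; see also [CC, Theorem 2]).** *Let $N$ be a symmetric nonnegative algebraic matrix that is not block-rank-one. Then computing $\sum_\sigma\prod_{uv\in E}N(\sigma_u,\sigma_v)$ for an input graph is #P-hard.*

**Lemma 2.2.** *If a finite language $G$ is not block-rank-one, then $\mathrm{TN}(G)$ is #P-hard and $G$ is not balanced.*

*Proof.* Let $\varphi$ be a violating function. The symmetric matrix
$$N(x,x')=\sum_y|\varphi(x,y)|^2|\varphi(x',y)|^2$$
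is a controlled function. By strict Cauchy–Schwarz it has a positive nonsingular $2\times2$ principal submatrix, so it is not block-rank-one. Its partition function on a graph is a controlled function with no free variables. This is a closed network of linear size, which proves hardness.

For a tuple $x$, let $p_x$ be the tensor product of the corresponding projectors, viewed as a vector. These vectors are nonzero and mutually orthogonal. Consider the gadget
$$\psi=\sum_{x,y}\varphi(x,y)\,p_x\otimes p_y\otimes(p_x\otimes p_y)=\sum_{x,y}c(x,y)\,|x\rangle|y\rangle|x,y\rangle ,$$
where $c(x,y)=\varphi(x,y)\|p_x\|^2\|p_y\|^2$. Put $w=|c|^2$ and $w_y=\sum_xw(x,y)$. The marginals $\rho_B,\rho_{AB},\rho_C$ are diagonal. The entry of $M-M^*$ between $|x\rangle|y'\rangle|x,y\rangle$ and $|x'\rangle|y'\rangle|x',y\rangle$ is
$$w_{y'}\,c(x,y)\overline{c(x',y)}\,\bigl[w(x,y')w(x',y)-w(x',y')w(x,y)\bigr].$$
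If all these entries vanished, then $w$, and hence $|\varphi|$, would be block-rank-one. ∎

**Lemma 2.3.** *In a block-rank-one language, any two members of a controlled family are proportional or orthogonal.*

*Proof.* The function $\varphi(x,x')=\langle g(x),g(x')\rangle$ is controlled. If it is nonzero at $(x,x')$, then rows $x$ and $x'$ share a nonzero column. So $|\varphi(x,x')|^2=\varphi(x,x)\varphi(x',x')$, which is equality in Cauchy–Schwarz. ∎

## 3. Extensions and tameness

### 3.1 Interpolation

Let $G$ be a finite language. An *interpolable set* is a set of tensors in a common space, not necessarily algebraic, built by finitely many uses of the following rules.

1. A single gadget forms an interpolable set.
2. Fix a gadget with $k$ unlabelled vertices, and interpolable sets $\mathcal S_1,\dots,\mathcal S_k$. Take all tensors obtained by putting a member of $\mathcal S_i$ at the $i$th unlabelled vertex, for each $i$.
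3. Given an interpolable set of operators, take all positive integer powers of its members, the inverses of its invertible members, and all real powers of its positive semidefinite members. Real powers are taken on the support, so $s^0$ is the support projector.
4. Take the topological closure of an interpolable set.

Write $s^{[n]}=(s\otimes\bar s)^{\otimes n}$. Its entries are monomials in a fixed number of variables. So for $s$ in a fixed space, these tensors span a space of dimension at most $D(n)$, for some polynomial $D$.

**Lemma 3.1.** *For each interpolable set $\mathcal S$, one can list in time polynomial in $n$ some gadgets $g_i$, together with their tensors over a fixed number field, such that $s^{[n]}\in\operatorname{span}\{g_i^{[n]}\}$ for all $s\in\mathcal S$.*

*Proof.* Use induction on the rules. Rule 1 is trivial. Rule 4 holds because linear subspaces are closed. For rule 2, the new $s^{[n]}$ is multilinear in $s_1^{[n]},\dots,s_k^{[n]}$, so we substitute all combinations of listed gadgets.

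For rule 3, if $t$ is obtained from $s$, then $t^{[n]}$ is a polynomial in the operator $s^{[n]}$. The powers of $s^{[n]}$ are the identity and the tensors $(s^j)^{[n]}$, so its minimal polynomial has degree at most $D(n)$. Each $(s^j)^{[n]}$ is a contraction of $s^{[jn]}$. It therefore suffices to list the identity and the gadgets $g^j$, where $1\le j\le D(n)$ and $g$ is in the list for parameter $jn$. All sizes and bit lengths are polynomial. ∎

### 3.2 Four extension steps

For an isometry $\iota:L\otimes R\to H$, define its *partial swap*
$$S_\iota=(\iota\otimes\iota)\,\tau_L\,(\iota\otimes\iota)^*\in\mathrm{End}(H\otimes H),$$
where $\tau_L$ exchanges the two copies of $L$.

An **extension** of a finite language is obtained by finitely many of the following steps. Each step adds algebraic tensors together with their conjugates.

- **(E1) Interpolation.** Add an algebraic member of an interpolable set.
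- **(E2) Factoring.** Add $s$, if $s\otimes t$ is a nonzero gadget for some $t$.
- **(E3) Pinning.** Add all projectors of a register.
- **(E4) New sorts.** Add a new sort $L$ and an isometry $\iota:L\to H$, if $\iota\iota^*$ is a gadget. Or add new sorts $L,R$ and an isometry $\iota:L\otimes R\to H$, if $S_\iota$ is a gadget.

Step (E2) is a version of the decomposition lemma of Lin and Wang [LW].

**Lemma 3.2.** *If $G'$ is an extension of $G$, then $\mathrm{TN}(G')$ reduces to $\mathrm{TN}(G)$. If $G$ is balanced, so is $G'$.*

*Proof.* It suffices to treat one step.

*Reduction for (E1) and (E2).* In both cases we can compute an expression for $s^{[n]}$ as a linear combination of gadgets in polynomial time. For (E1), solve the linear system given by Lemma 3.1. For (E2), contracting $t$ with $\bar t$ shows that $s\otimes\bar s$ is a gadget. So we can evaluate networks with equally many copies of $s$ and $\bar s$.

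Define the *charge* of a closed network as the number of copies of $s$ minus the number of copies of $\bar s$. Taking disjoint unions and conjugates shows that the charges of networks with nonzero value form a subgroup $k\mathbb Z$. Fix such a network $\Omega_0$ of charge $k$. An input whose charge is not in $k\mathbb Z$ has value zero. For any other input, add linearly many disjoint copies of $\Omega_0$ or $\bar\Omega_0$ to reach charge zero. Evaluate the result and divide by the known factor.

*Balance for (E1) and (E2).* Let $\psi$ be a gadget of $G'$. For (E1), $M(\psi)-M(\psi)^*$ is a linear function of $s^{[n]}$ for some $n$. It vanishes when $s$ is replaced by any gadget of $G$, so it vanishes at $s$ by Lemma 3.1. For (E2), $\psi\otimes\bar\psi$ is a gadget of $G$, and Lemma 2.1(4) applies.

*Reduction for (E3).* Let the register be $P_1,\dots,P_k$. For $y\in[k]^k$ and a closed network $\Omega$ over $G'$, let $Z_y(\Omega)$ be its value after each $P_i$ is replaced by $P_{y_i}$. We want $Z_e(\Omega)$, where $e=(1,\dots,k)$. The sum $\sum_yZ_y(\Omega)$ is controlled and has no free variables, so the oracle computes it.

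Each $Z_y$ is a multiplicative character of the monoid of closed networks under disjoint union. Distinct characters are linearly independent. Hence there are fixed networks $\Omega_j$ and algebraic numbers $c_j$ such that $\sum_jc_jZ_y(\Omega_j)$ equals $1$ when $Z_y=Z_e$ as functions, and $0$ otherwise. Then
$$\sum_jc_j\sum_yZ_y(\Omega\sqcup\Omega_j)=|\{y:Z_y=Z_e\}|\cdot Z_e(\Omega).$$

*Balance for (E3).* For a gadget $\psi$ of $G'$, define $\psi_y$ by the same replacement. Put $p_y=P_{y_1}\otimes\dots\otimes P_{y_k}$. Then $\sum_y\psi_y\otimes p_y\otimes p_y\otimes p_y$ is a gadget of $G$. Give one copy of $p_y$ to each party. By Lemma 2.1(1) and (3), every $\psi_y$ is balanced.

*Step (E4).* We treat the second form. The first is the same with $R$ omitted. Consider a network with no dangling legs of the new sorts. It contains equally many copies of $\iota$ and $\iota^*$, say $k$ of each. Together they form an operator
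$$\iota^{\otimes k}(\pi_L\otimes\pi_R)(\iota^*)^{\otimes k},$$
where $\pi_L$ and $\pi_R$ permute the copies of $L$ and $R$. This operator is a product of a permutation of the copies of $H$, at most $k$ partial swaps, and $(\iota\iota^*)^{\otimes k}$. The projector $\iota\iota^*$ is a multiple of a partial trace of $S_\iota$. So the network can be rewritten as a gadget of $G$ of linear size. This gives the reduction.

Now let $\psi$ be any gadget of $G'$. In $\psi\otimes\bar\psi$, pair each dangling leg of type $L$ or $\bar L$ with its conjugate leg, which lies in the same party. Apply $Y\mapsto\iota(Y\otimes I_R)\iota^*$ to each pair. This map is a gadget and a multiple of an isometry. Do the same for $R$. The result has no dangling legs of the new sorts, so it is balanced. By Lemma 2.1(2) and (4), so is $\psi$. ∎

### 3.3 Tame languages

A language $F$ is **tame** if every extension of every finite sublanguage is block-rank-one. Lemmas 2.2 and 3.2 give the following.

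**Proposition 3.3.** *If $F$ is not tame, then $F$ is not balanced, and $\mathrm{TN}(F_0)$ is #P-hard for some finite sublanguage $F_0$.*

A tensor on the sorts of $F$ is **available** if it is a gadget of an extension of a finite sublanguage. An extension step remains valid in a larger language. So any finitely many available tensors belong to one extension. This has three consequences.

- Available tensors are closed under gadget operations and (E1)–(E3).
- If $F$ is tame, every language consisting of available tensors is tame.
- Applying (E4) with an available projector or partial swap preserves tameness. It does not change which tensors on the old sorts are available.

In Sections 4 and 5 we fix a tame language and add sorts by (E4) whenever needed. Registers and controlled families may use any available tensors. A factorization of a subspace as $L\otimes R$ is called *available* if its partial swap is available.

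## 4. Tame languages have only triangle sums

Every unital $*$-subalgebra $\mathcal A\subseteq\mathrm{End}(H)$ has the form
$$H=\bigoplus_xL_x\otimes R_x,\qquad \mathcal A=\bigoplus_x\mathrm{End}(L_x)\otimes I_{R_x}. \tag{3}$$
Write $P_x$ for the projector onto the $x$th summand, and put $l_x=\dim L_x$ and $r_x=\dim R_x$. Let $E_{\mathcal A}$ be the orthogonal projector from $\mathrm{End}(H)$ onto $\mathcal A$. We write $\operatorname{Tr}$ for the trace of a linear map on a space of matrices.

**Lemma 4.1.** *If $E_{\mathcal A}$ is available, then $(P_x)$ is a register and every factorization in (3) is available.*

*Proof.* The operators $r_x^{-1/2}e_{jk}\otimes I_{R_x}$, where the $e_{jk}$ are matrix units on $L_x$, form an orthonormal basis of $\mathcal A$. So by (2), $E_{\mathcal A}$ can be read as $S=\sum_xr_x^{-1}S_x$, where $S_x$ is the partial swap of $L_x\otimes R_x$. The support projector of $S^2$ is $\sum_xP_x\otimes P_x$, which is therefore available. Then (E3) gives $P_x$, and $S_x=r_x(P_x\otimes P_x)S$. ∎

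The next lemma is the main hardness argument.

**Lemma 4.2.** *Let $\Psi$ be an available positive semidefinite operator on $\mathrm{End}(H)$ with $\Psi(Y^*)=\Psi(Y)^*$. Suppose that $\Psi(I)=I$ and that all eigenvalues of $\Psi$ on $I^\perp$ are less than $1$. Then $\Psi$ vanishes on $I^\perp$.*

*Proof.* Suppose the largest eigenvalue on $I^\perp$ is $\lambda\in(0,1)$. Its eigenspace has an algebraic orthonormal basis $a_1,\dots,a_s$ of traceless Hermitian matrices. Let $\Gamma$ be the group generated by the unitaries $\exp(\sqrt{-1}\,ta_i)$, $t\in\mathbb R$. It acts unitarily on every tensor product $U$ of copies of $H$ and $\bar H$.

*Step 1: the projector $\Pi_U$ onto the $\Gamma$-invariant vectors of $U$ is available.*

Let $a^{(j)}$ act on the $j$th factor of $U$, as $a$ if that factor is $H$ and as $-a^{\mathsf T}$ if it is $\bar H$. The invariant vectors form the kernel of the positive semidefinite algebraic operator
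$$C_U=\sum_i\Bigl(\sum_ja_i^{(j)}\Bigr)^2=\sum_{j,k}\sum_ia_i^{(j)}a_i^{(k)}.$$
Put $d=\dim H$ and $\varepsilon_n=d\lambda^n$. By (2), the gadget $d\Psi^n$ can be read as
$$I\otimes I+\varepsilon_n\sum_ia_i\otimes a_i+o(\varepsilon_n).$$
Let its two factors act on factors $j$ and $k$ of $U$. We transpose them on copies of $\bar H$, and we compose them if $j=k$. This gives a gadget
$$I\pm\varepsilon_n\sum_ia_i^{(j)}a_i^{(k)}+o(\varepsilon_n).$$
It is invertible for large $n$. If the sign is $+$, replace it by its inverse.

The product over all $(j,k)$ is an operator $T_n=I-\varepsilon_nC_U+o(\varepsilon_n)$. By rules 2 and 3, all $T_n$ and all their powers lie in one interpolable set. Moreover,
$$\lim_{t\to\infty}\ \lim_{n\to\infty}T_n^{\lfloor t/\varepsilon_n\rfloor}=\lim_{t\to\infty}e^{-tC_U}=\Pi_U .$$
Since $\Pi_U$ is algebraic, it is available.

*Step 2: a matrix that is not block-rank-one.*

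Put $U_1=H\otimes\bar H$ and $U_2=U_1\otimes U_1$. The projector $\Pi_{U_2\otimes\bar U_2}$ is $E_{\mathcal A}$, where $\mathcal A$ is the commutant of $\Gamma$ on $U_2$. By Lemma 4.1, the projectors $P_\mu$ onto the isotypic components of $U_2$ form a register. It is indexed by the irreducible representations that occur in $U_2$. So
$$\varphi(\mu,\nu)=\operatorname{tr}\bigl[\Pi_{U_2\otimes U_1\otimes\bar U_2}\,(P_\mu\otimes I\otimes P_\nu^{\mathsf T})\bigr]$$
is a controlled function. It is nonzero exactly when $\nu$ occurs in $\mu\otimes U_1$.

Since $a_1$ is not scalar, the largest eigenvalue $h$ of its action $Y\mapsto[a_1,Y]$ on $U_1$ is positive. Choose an irreducible $\mu$ in $U_1$ on which $a_1$ has eigenvalue $h$. Choose an irreducible $\nu$ in $\mu\otimes U_1$ on which it has eigenvalue $2h$.

The trivial representation $\mathbf 1$ occurs in $U_1$. Hence $\mathbf 1,\mu,\nu$ all occur in $U_2$, and
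$$\varphi(\mathbf 1,\mu)\ne0,\qquad\varphi(\mu,\mu)\neq0,\qquad\varphi(\mu,\nu)\ne0 .$$
But $\varphi(\mathbf 1,\nu)=0$, because $2h$ is not an eigenvalue on $U_1$. So rows $\mathbf 1$ and $\mu$ share a nonzero column and are not proportional. This contradicts tameness. ∎

A map on matrices is *completely positive* if it has the form $Y\mapsto\sum_ik_iYk_i^*$.

**Lemma 4.3.** *Let $\Psi$ be an available completely positive map on $\mathrm{End}(H)$. Suppose that $\Psi(I)=I$ and that $\Psi$ is positive semidefinite as an operator on $\mathrm{End}(H)$. Then $\Psi=E_{\mathcal A}$ for a unital $*$-subalgebra $\mathcal A$.*

*Proof.* Since $\Psi$ is unital and self-adjoint, $\sum k_ik_i^*=\sum k_i^*k_i=I$. Therefore
$$\sum_i\|k_iY-Yk_i\|^2=2\|Y\|^2-2\langle Y,\Psi(Y)\rangle .$$
So the spectrum of $\Psi$ lies in $[0,1]$, and its fixed space $\mathcal A$ is the commutant of the $k_i$. This algebra is closed under adjoints because $\Psi$ preserves adjoints. The projector $E_{\mathcal A}=\lim\Psi^n$ is available, so Lemma 4.1 applies.

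In the decomposition (3), each $k_i$ has the form $\bigoplus_xI_{L_x}\otimes k_{i,x}$. So on $P_x\mathrm{End}(H)P_y$ the map $\Psi$ acts as $\mathrm{id}\otimes\Psi_{xy}$, where $\Psi_{xy}$ is positive semidefinite on $\mathrm{Hom}(R_y,R_x)$.

The map $\Psi_{xx}$ is available after we make $L_x,R_x$ sorts and trace out $L_x$. Its only fixed points are scalars. By Lemma 4.2 it is the projector onto the scalars.

For $x\ne y$, all eigenvalues of $\Psi_{xy}$ are less than $1$. Suppose $\Psi_{xy}\ne0$, and choose $n$ with $0<\operatorname{Tr}\Psi_{xy}^n<1$. The function
$$\varphi(x,y)=\operatorname{Tr}\bigl(Y\mapsto P_x\Psi^n(Y)P_y\bigr)=l_xl_y\operatorname{Tr}\Psi_{xy}^n$$
is controlled and symmetric, with diagonal entries $l_x^2$. Its principal submatrix on $\{x,y\}$ is positive and nonsingular. This contradicts tameness. Hence $\Psi=E_{\mathcal A}$. ∎

**Proposition 4.4.** *Every nonzero available $\psi\in A\otimes B\otimes C$ is a triangle sum. The decomposition (1) can be chosen so that the projectors onto the $A_x$ form a register and the factorizations $A_x=A_x'\otimes A_x''$ are available.*

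*Proof.* The three support projectors are available. By (E4) we may assume that $\psi$ has full support on each party. Read $\psi$ as an injective operator $H\to B\otimes C$, where $H=\bar A$. Write its polar decomposition as $Wp$, with $W$ an isometry and $p$ positive definite. Both are available by (E1).

*Step 1: the form of $W$.* This step uses the Petz recovery map and standard arguments from quantum error correction; compare [KL, HJPW]. Put
$$\Phi(Y)=\operatorname{tr}_C(WYW^*),\qquad\sigma=\Phi(I),\qquad\Lambda(Y)=\sigma^{-1/2}\Phi(Y)\sigma^{-1/2}.$$
Here $\sigma$ is invertible, and $\Phi^*(b)=W^*(b\otimes I)W$. The maps $\Lambda$ and $\Phi^*$ are available, unital and completely positive. Also
$$\langle Y,\Phi^*\Lambda(Y)\rangle=\|\sigma^{-1/4}\Phi(Y)\sigma^{-1/4}\|^2 .$$
So $\Phi^*\Lambda$ is positive semidefinite and has the same range as $\Phi^*$. By Lemma 4.3 it equals some $E_{\mathcal A}$. Decompose $H$ as in (3).

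Let $a\in\mathcal A$ be unitary. Unital completely positive maps are contractive in operator norm, so $\Lambda(a)$ is a contraction. Its compression $W^*(\Lambda(a)\otimes I)W=a$ preserves norms. Hence
$$(\Lambda(a)\otimes I)W=Wa .$$
By linearity this holds for all $a\in\mathcal A$. Since the support on $B$ is full, an operator $b$ is determined by $(b\otimes I)W$. It follows that $\Lambda$ restricts to a unital $*$-homomorphism on $\mathcal A$, and that $W$ intertwines the two actions of $\mathcal A$. Thus
$$B=\bigoplus_xL_x\otimes N_x,\qquad W=\bigoplus_xI_{L_x}\otimes W_x,$$
with isometries $W_x:R_x\to N_x\otimes C$.

Write $W_x=\sum_ie_i\otimes k_{x,i}$, where $(e_i)$ is an orthonormal basis of $N_x$ and $k_{x,i}:R_x\to C$. For every $t:L_y\to L_x$ we have
$$t\otimes k_{x,i}^*k_{y,j}=\Phi^*(t\otimes|e_i\rangle\langle e_j|)\in\mathcal A .$$
So $k_{x,i}^*k_{y,j}$ is zero for $x\neq y$ and is a scalar for $x=y$. Choose the basis of each $N_x$ to diagonalize this Hermitian matrix of scalars. Then the $k_{x,i}$ are multiples of isometries with mutually orthogonal ranges. Since the supports on $B$ and $C$ are full, they are nonzero and their ranges span $C$. We obtain
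$$C=\bigoplus_xR_x\otimes N_x',\qquad W=\bigoplus_xI_{L_x}\otimes I_{R_x}\otimes\beta_x, \tag{4}$$
where $\beta_x\in N_x\otimes N_x'$ has rank $n_x=\dim N_x=\dim N_x'$.

*Step 2: every available positive definite operator $s$ on a product $L\otimes R$ of two sorts is a tensor product.*

Apply Step 1 to the vector $s\in L\otimes R\otimes(\bar L\otimes\bar R)$. It has full support on all three parties. The dimension of the third party is the product of the other two, so
$$\sum_xr_xn_x=\Bigl(\sum_xl_xr_x\Bigr)\Bigl(\sum_xl_xn_x\Bigr).$$
This forces a single summand, with $l_x=1$. By (4), the marginal on the first two parties is then a tensor product. That marginal is $s^2$, so $s$ is a tensor product too.

*Step 3: the form of $p$.*

Return to the original $\psi$. By Lemma 4.1, $pP_xp$ is a controlled family. Its members are linearly independent, so they are orthogonal by Lemma 2.3. For $x\neq y$ this gives
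$$0=\langle pP_xp,pP_yp\rangle=\|P_xp^2P_y\|^2.$$
Hence $p$ commutes with every $P_x$. Its restriction to $L_x\otimes R_x$ is available by (E4), and by Step 2 it has the form $\alpha_x\otimes\gamma_x$.

Together with (4), this puts $Wp$ in the form (1). The remaining assertions follow from Lemma 4.1 by conjugation. ∎

## 5. Primitive sorts

A sort $V$ is **primitive** if it has neither of the following:

- a register of at least two projectors that sum to $I_V$;
- an available factorization $V=L\otimes R$ with both dimensions at least $2$.

By Lemma 4.1, if $V$ is primitive and $E_{\mathcal A}$ is available on $\mathrm{End}(V)$, then $\mathcal A$ is $\mathbb CI$ or $\mathrm{End}(V)$.

Suppose $V$ has an algebraic orthonormal basis $(e_g)$ indexed by a finite abelian group. The *Weyl operators* are the maps $e_g\mapsto\chi(g)e_{g+h}$, where $h$ is a group element and $\chi$ is a character. They form an orthogonal basis of $\mathrm{End}(V)$.

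We call $V$ a **Weyl sort** if, for some such basis, the projectors onto the lines spanned by the Weyl operators $u_\lambda$ form a register on $\mathrm{End}(V)$. By (2), the maps $\mathrm{Ad}(u_\lambda):Y\mapsto u_\lambda Yu_\lambda^*$ then form a controlled family. Every one-dimensional sort is a Weyl sort.

In the next two lemmas, $V$ is primitive of dimension $d\ge2$. The tensor $\psi$ is available, and its leg $1$ has type $V$ and full support. Legs of type $\bar V$ are handled by conjugation.

Call a set $S$ of other legs *blind* if $\rho_{\{1\}\cup S}$ is the tensor product of an operator on leg $1$ and an operator on $S$. The empty set is blind. The set of all other legs is not blind.

**Lemma 5.1.** *If $S$ is not blind, then the support of $\psi$ on $S$ factors as $S'\otimes S''$, with $\dim S'=d$, in such a way that $\psi=\alpha\otimes\beta$. Here $\alpha\in V\otimes S'$ has rank $d$, and $\beta$ lies in the product of $S''$ with the remaining legs.*

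*Proof.* Apply Proposition 4.4 to leg $1$, the set $S$, and the remaining legs. By primitivity there is only one summand, and one of $A',A''$ has dimension $1$. If $\dim A'=1$, then $S$ is blind. So $\dim A''=1$, which is the claim. ∎

**Lemma 5.2.** *If some minimal non-blind set has at least two elements, then $V$ is a Weyl sort.*

*Proof.* Applying $\rho_1^{-1/2}$ to leg $1$ does not change which sets are blind. So assume $\rho_1=I$. Split the minimal set into nonempty parts $B$ and $C$, both of which are blind. Regard the marginal
$$\theta=\rho_{1BC}\in\mathrm{End}(V)\otimes\mathrm{End}(B)\otimes\mathrm{End}(C)$$
as a vector with three parties.

By Lemma 5.1, $\theta$ is the tensor product of $|\alpha\rangle\langle\alpha|$ with a nonzero operator on $S''$. So its support on the first party is all of $\mathrm{End}(V)$. Proposition 4.4 gives a triangle decomposition of $\theta$ in which
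$$\mathrm{End}(V)=\bigoplus_\lambda A_\lambda,\qquad A_\lambda=A'_\lambda\otimes A''_\lambda,$$
and the projectors onto the $A_\lambda$ form a register.

*One summand is $\mathbb CI$.* Apply any linear functional to the second party of a triangle sum. By (1), the support of the result on the first party has the form $\bigoplus_\lambda T_\lambda\otimes A''_\lambda$, with $T_\lambda\subseteq A_\lambda'$. For the trace functional the result is $\rho_{1C}=I\otimes\rho_C/d$, whose support on the first party is $\mathbb CI$. So $I$ lies in a single summand $A_0$, and $\dim A_0''=1$. Exchanging $B$ and $C$ gives $\dim A_0'=1$. Thus $A_0=\mathbb CI$.

*Each summand is spanned by a unitary.* By (2), the maps $\Phi_\lambda(Y)=\sum_aaYa^*$ form a controlled family, where $a$ runs over an orthonormal basis of $A_\lambda$. We have $\Phi_0=\mathrm{id}/d$.

The maps $\Phi_\lambda^*\Phi_\lambda$ also form a controlled family. Each has positive trace, so none is orthogonal to $\Phi_0^*\Phi_0$. By Lemma 2.3, each is a multiple of the identity map. By (2), this says that $\sum_{a,b}|a^*b\rangle\langle a^*b|$ is a multiple of $|I\rangle\langle I|$. So every $a^*b$ is scalar. Hence $A_\lambda=\mathbb Cu_\lambda$ for a unitary $u_\lambda$, and $\Phi_\lambda=\mathrm{Ad}(u_\lambda)/d$.

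*These unitaries commute up to scalars.* The function
$$\varphi(\lambda,\mu)=d^4\operatorname{Tr}(\Phi_\lambda\Phi_\mu\Phi_\lambda^*\Phi_\mu^*)=|\operatorname{tr}(u_\lambda u_\mu u_\lambda^*u_\mu^*)|^2$$
is controlled. It equals $d^2$ when $\lambda=0$ or $\mu=0$. Since it is block-rank-one, it equals $d^2$ everywhere. So every commutator is scalar.

*They are Weyl operators.* The $u_\lambda$ form a basis of common eigenvectors of the maps $\mathrm{Ad}(u_\mu)$. No two of them lie in the same common eigenspace, since their quotient would commute with all of $\mathrm{End}(V)$. A product $u_\lambda u_\mu$ is again a common eigenvector, so it is a multiple of some $u_\nu$.

The lines $\mathbb Cu_\lambda$ therefore form an abelian group of order $d^2$. The commutator is a nondegenerate alternating bicharacter on it. By the standard structure theorem for such bicharacters, the group is a product $\Gamma\times\Gamma'$, where the bicharacter is trivial on each factor and identifies $\Gamma'$ with the dual of $\Gamma$.

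Rescale the commuting unitaries in each factor to obtain unitary representations $X$ of $\Gamma$ and $Z$ of $\Gamma'$. Take a common unit eigenvector $e_0$ of $Z$, and twist $Z$ by a character so that it fixes $e_0$. The $d$ vectors $e_g=X_ge_0$ have distinct characters under $Z$, so they form an orthonormal basis. In this basis the $u_\lambda$ are multiples of the Weyl operators. ∎

**Lemma 5.3.** *On a primitive Weyl sort, every available positive semidefinite operator $p$ is scalar.*

*Proof.* Assume that $p\ne0$ and that the dimension $d$ is at least $2$. Let $u_0=I$, and put
$$w_\lambda=\frac{|\operatorname{tr}(u_\lambda^*p)|^2}{d\operatorname{tr}p^2},\qquad\Theta=\sum_\lambda w_\lambda\,\mathrm{Ad}(u_\lambda).$$
Then $\sum_\lambda w_\lambda=1$ and $w_0\ge1/d$. The function $w_\lambda$ is controlled, so $\Theta$ is available. By Lemma 4.3 and primitivity, $\Theta^*\Theta$ is $E_{\mathbb CI}$ or the identity.

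In the first case $\Theta$ fixes $I$ and vanishes on $I^\perp$, so $\operatorname{Tr}\Theta=1$. But $\operatorname{Tr}\Theta=d^2w_0\ge d$, a contradiction.

In the second case, (2) shows that $u_\lambda^*u_\mu$ is scalar whenever $w_\lambda w_\mu>0$. So $w_\lambda=0$ for $\lambda\ne0$, and $p$ is scalar. ∎

## 6. Summing over a register

This section adapts the algorithm of Cai and Chen [CC], using the compact representations of Bulatov and Dalmau [BD] and Dyer and Richerby [DR]. In our setting the weight of an assignment is the value of a smaller tensor network, and it need not be a product of local weights.

Let $F$ be a bounded language. For every sort $V$, fix an algebraic orthogonal decomposition $V=\bigoplus_{x\in D_V}V_x$ into nonzero subspaces, with projectors $P_x$. The *block language* $F^\circ$ has the sorts $V_x$. Its tensors are all blocks of the tensors of $F$.

**Proposition 6.1.** *Suppose that $|\varphi|$ is block-rank-one, for every division of its variables, whenever $\varphi$ is a controlled function built from tensors of $F$ and symbols for these projectors. Then $\mathrm{TN}(F)$ reduces to $\mathrm{TN}(F^\circ)$.*

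*Proof.* In this proof, "controlled" refers only to $F$ and these projectors. The proof of Lemma 2.3 applies to such families.

**A Mal'tsev operation.** Call a relation *definable* if it is the set on which some controlled function is nonzero. Definable relations are closed under conjunction, by taking products. They are closed under projection, by summing $|\varphi|^2$. They are also *rectangular*: if $(x,y),(x',y),(x',y')$ belong to one, so does $(x,y')$.

We claim that there are operations $m:D_V^3\to D_V$ satisfying
$$m(a,b,b)=m(b,b,a)=a$$
that preserve every definable relation when applied coordinatewise.

Introduce a variable $z_{abc}$ ranging over $D_V$ for every $V$ and all $a,b,c\in D_V$. An assignment to these variables is a family of ternary operations. Let $R$ be the smallest definable relation on them that contains the three coordinate projections. It exists because there are only finitely many relations on these variables.

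If $u,v,w$ lie in a definable relation $S$, then the condition $(z_{u_iv_iw_i})_i\in S$ is definable and holds for the three projections. So every member of $R$ preserves $S$.

Now project $R$ to the two groups of variables $(z_{abb})_{a,b}$ and $(z_{bba})_{a\ne b}$. The three projections give the patterns $(a;b)$, $(b;b)$ and $(b;a)$. Rectangularity gives $(a;a)$, which proves the claim. Fix such an $m$.

**Frames.** Let $R\subseteq D_1\times\dots\times D_n$ be closed under $m$. A *fork* of $R$ is a triple $(i,a,b)$ for which there are $u,u'\in R$ that agree before coordinate $i$ and satisfy $u_i=a$ and $u_i'=b$. We allow $a=b$. A *frame* lists one witnessing pair $u,u'$ for each fork, so it has $O(n)$ tuples.

The basic observation is this. If $t\in R$ has $t_i=a$, then $m(t,u,u')\in R$ agrees with $t$ before coordinate $i$ and has value $b$ there.

A *congruence* on $R$ is an equivalence relation preserved by $m$. Given a frame for $R$, we can do the following in polynomial time.

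(i) *Test membership in $R$.* Start from any tuple of the frame and correct its coordinates from left to right, using the observation. This reaches the given tuple exactly when it lies in $R$. In particular, the frame generates $R$ under $m$.

(ii) *Find representatives of all classes of a congruence that has $O(1)$ classes and a polynomial-time equivalence test.* Close the frame under $m$, keeping one tuple in each class.

(iii) *Find a frame for the tuples of $R$ with a prescribed prefix.* Fix one coordinate at a time. Suppose the coordinates before $j$ are already constant, and we prescribe $x_j=c$. Apply (ii) to agreement on coordinates $i$ and $j$. This finds, for each $(i,a)$, a tuple $t$ with $t_j=c$ and $t_i=a$ if one exists. For $i>j$, the pairs $t,m(t,u,u')$ witness all forks of the new relation. For $i\le j$, only forks with $a=b$ remain.

(iv) *Find a frame for a union $R'$ of classes of a congruence as in (ii), provided that $R'$ is closed under $m$ and we can test which classes it contains.* Refine the congruence by the value of coordinate $i$. By (ii), find $t\in R'$ with $t_i=a$ if one exists. By (iii), restrict $R$ to the prefix $t_1,\dots,t_{i-1}$. By (ii) again, find there a tuple of $R'$ with $i$th coordinate $b$ if one exists. The observation, applied to $R'$, shows that this finds every fork of $R'$.

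Also, truncating a frame gives a frame for the projection to an initial set of coordinates.

**Finding the support.** Let $\Omega$ be a closed network with edges $1,\dots,n$. For a labelling $x$ of the edges, insert $P_{x_i}$ at both ends of every edge $i$. Let $\psi_t(x)$ be the tensor obtained by joining only the edges $1,\dots,t$ and leaving the others cut. The relation
$$R_t=\{x:\psi_t(x)\neq0\}$$
is definable, by the function $\|\psi_t(x)\|^2$. We compute frames for $R_0,\dots,R_n$ in turn.

The relation $R_0$ says that the selected block at every vertex is nonzero. Start with a frame for the full product and impose these conditions one at a time by (iv). For each vertex, the congruence is agreement on its incident edges.

Suppose we have a frame for $R_t$. Let $\rho(x)$ be the marginal of $\psi_t(x)$ on the two ends of edge $t+1$. This is a controlled family in a space of bounded dimension, and it is nonzero exactly on $R_t$.

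By Lemma 2.3, proportionality of the $\rho(x)$ has $O(1)$ classes on $R_t$, and it is defined by $\operatorname{tr}(\rho(x)\rho(x'))\ne0$. So it is a congruence. We can test it with the oracle for $\mathrm{TN}(F^\circ)$, since all labels in this closed network are fixed.

Joining edge $t+1$ gives $\|\psi_{t+1}(x)\|^2=\langle I|\rho(x)|I\rangle$. So $R_{t+1}$ is a union of classes, and the oracle tells us which ones. Operation (iv) gives its frame.

**Computing the sum.** Put $\varphi_n=\psi_n$ and
$$\varphi_{t-1}(x_1,\dots,x_{t-1})=\sum_a\varphi_t(x_1,\dots,x_{t-1},a).$$
The value of $\Omega$ is $\varphi_0$. We have a frame for $\{\varphi_n\ne0\}$, and the oracle evaluates $\varphi_n$.

Suppose we have a frame for $\{\varphi_t\ne0\}$ and can evaluate $\varphi_t$. Truncation gives a frame for the set of $x$ whose row $\varphi_t(x,\cdot)$ is nonzero. The inner product of two rows is a controlled function. As in Lemma 2.3, any two rows are therefore proportional or orthogonal. So proportionality of nonzero rows is a definable congruence with $O(1)$ classes, and we can test it.

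Each class is closed under $m$, because $m(x,x,x)=x$. By (ii) and (iv), compute a representative $x^c$ and a frame for each class $c$. Choose $a_c$ with $\varphi_t(x^c,a_c)\ne0$, and store
$$\kappa_c=\frac{\sum_a\varphi_t(x^c,a)}{\varphi_t(x^c,a_c)} .$$
For $x$ in class $c$ we have
$$\varphi_{t-1}(x)=\kappa_c\,\varphi_t(x,a_c).$$
Outside these classes $\varphi_{t-1}$ vanishes. The class of $x$ is found by (i), with no evaluation of $\varphi_t$. So evaluating $\varphi_{t-1}$ takes polynomial time plus at most one evaluation of $\varphi_t$.

The definable relation $\{\varphi_{t-1}\neq0\}$ is the union of the classes with $\kappa_c\ne0$, and (iv) gives its frame. Continuing down to $t=1$ computes $\varphi_0$. Every stored number is a ratio of partial sums of the original network, so all bit lengths are polynomial. ∎

## 7. The algorithm

**Theorem 7.1.** *If $F$ is bounded and tame, then $\mathrm{TN}(F)$ is computable in polynomial time.*

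*Proof.* We use induction on the multiset of dimensions of the sorts. Replacing one element of a multiset by finitely many smaller positive integers is a well-founded operation.

All choices of sorts, bases and number fields below depend only on $F$. The final algorithm is thus a composition of a fixed finite number of polynomial-time reductions.

**Case 1: some sort $V$ has a register of at least two projectors that sum to $I_V$.**

Use this decomposition for $V$ and the trivial decomposition for the other sorts. By (E3) and (E4), the block language $F^\circ$ is bounded and tame. It replaces $V$ by smaller sorts. Apply Proposition 6.1 and induction.

**Case 2: some sort has an available factorization $V=L\otimes R$ with both dimensions at least $2$.**

Replace every leg of type $V$ or $\bar V$ by two legs. This preserves the values of networks. By (E4) the new language is bounded and tame, so induction applies.

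**Case 3: all sorts are primitive, and some sort is not a Weyl sort.**

Among the sorts that are not Weyl sorts, choose $V$ of largest dimension $d$. Then $d\ge2$. We eliminate $V$.

Let $\mathcal U$ be the set of nonzero proper subspaces of $V$ whose projectors are available. This set may be infinite, but its set of projectors is totally bounded. So there are $U_1,\dots,U_k\in\mathcal U$ such that every $U\in\mathcal U$ satisfies $\|P_U-P_{U_j}\|<1$ in operator norm for some $j$. For this $j$, the projector $P_{U_j}$ maps $U$ bijectively onto $U_j$.

Add the $U_j$ as sorts, with isometries $\iota_j:U_j\to V$. Let $K$ be a conjugation-closed number field containing the entries of $F$ and of the $\iota_j$. Let $r\ge2$ bound the arities in $F$.

Let $f\neq0$ be an available tensor over $K$ of arity between $3$ and $r$, and suppose its leg $1$ has type $V$. A leg of type $\bar V$ is handled by conjugation. Let $U$ be the support of $f$ on leg $1$. We split a binary tensor off this leg.

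*Suppose $U\neq V$.* Then $U\in\mathcal U$, and $P_U$ has entries in $K$. Find $j$ such that $c=\iota_j^*P_U$ maps $U$ bijectively onto $U_j$. Put $c^+=c^*(cc^*)^{-1}$. Both $c$ and $c^+$ are available over $K$, and $c^+c=P_U$. Acting on leg $1$, we have $f=c^+(cf)$. Replace $f$ by the binary tensor $c^+$ joined to $cf$. The tensor $cf$ has one fewer leg of type $V$.

*Suppose $U=V$.* Since $V$ is not a Weyl sort, Lemma 5.2 shows that some single leg $i$ is not blind. Let $V'$ be its sort.

We claim that $\dim V'\le d$. Otherwise $V'$ is one of the original sorts, and it is a primitive Weyl sort by the choice of $V$. By Lemma 5.3, $f$ has full support on leg $i$. Lemma 5.1, with the roles of legs $1$ and $i$ exchanged, then gives $\dim V'\le d$, a contradiction.

Now apply Lemma 5.1 with $S=\{i\}$. The claim forces $\dim S''=1$. So $f=\alpha\otimes\beta$, where $\alpha$ is a binary tensor on legs $1$ and $i$. Linear algebra finds $i$ and such factors over $K$. They are available by (E2).

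Given an input network, output zero if one of its tensors is zero. Otherwise repeat these replacements, at most $r$ times for each original vertex. Afterwards $V$ and $\bar V$ occur only on tensors of arity at most $2$.

The edges of type $V$ now form paths and cycles. Contract them by matrix multiplication. This takes polynomial time and produces scalars and available tensors of arity at most $2$, all of polynomial bit length.

We have reduced $\mathrm{TN}(F)$ to $\mathrm{TN}(F')$, where $F'$ consists of all available tensors over $K$ of arity at most $r$ on the sorts other than $V$. This language is bounded and tame. It replaces $V$ by the smaller sorts $U_1,\dots,U_k$, so induction applies.

**Case 4: all sorts are Weyl sorts.**

This case is a form of the Gottesman–Knill theorem [Go]. Write every sort in its Weyl basis. A *Weyl product* is a tensor product of Weyl operators, multiplied by a scalar of modulus $1$.

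Call $f$ a *stabilizer tensor* if $|f\rangle\langle f|$ is a scalar multiple of $\sum_{s\in\mathcal G}s$ for some finite group $\mathcal G$ of Weyl products. Zero tensors are included.

Suppose that $uf$ is proportional or orthogonal to $f$ for every Weyl product $u$. Expanding $|f\rangle\langle f|$ in the Weyl basis then shows that $f$ is a stabilizer tensor. For $f\neq0$, the group $\mathcal G$ consists of the Weyl products that fix $f$.

This condition holds for every $f\in F$, by Lemma 2.3 applied to the controlled family $u|f\rangle\langle f|u^*$. It also holds for the indicator function of any subgroup, by orthogonality of characters. In particular it holds for bare wires and for
$$\Delta_V=\sum_g|e_g\rangle\langle e_g|\otimes|e_g\rangle\langle e_g| .$$

Stabilizer tensors are closed under tensor products. They are also closed under joining two legs. To see this, let $\omega$ be the normalized wire on those legs, and write $s=s_1\otimes s_2$ with $s_1$ acting on them. The number $\langle\omega|s_1|\omega\rangle$ is zero unless $\omega$ is an eigenvector of $s_1$. The elements $s\in\mathcal G$ for which it is an eigenvector form a subgroup. On that subgroup, $s\mapsto\langle\omega|s_1|\omega\rangle s_2$ is a homomorphism. So $\langle\omega|\sum_ss|\omega\rangle$ is a multiple of the sum over its image.

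Decompose each sort into the lines $\mathbb Ce_g$. Let $\varphi(x,y)$ be a controlled function built from $F$ and the projectors onto these lines. In the notation of Lemma 2.2, $\sum_{x,y}\varphi(x,y)\,p_x\otimes p_y$ is a gadget of $F\cup\{\Delta_V\}_V$. So it is a stabilizer tensor.

Its squared absolute values are, up to a common scalar, the diagonal entries of $\sum_{s\in\mathcal G}s$. Only the subgroup of diagonal operators contributes. For such an operator, the entry corresponding to $(x,y)$ has the form $s'(x)s''(y)$, and this entry is a character of the subgroup.

Thus $|\varphi(x,y)|$ is a fixed constant if $s'(x)s''(y)=1$ for all diagonal $s\in\mathcal G$, and it is zero otherwise. Two rows with a common nonzero column are therefore equal, and Proposition 6.1 applies. All sorts of the block language have dimension $1$, so its networks are evaluated by multiplying scalars.

The four cases are exhaustive. ∎

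## 8. Proofs of the main results

**Proof of Theorem 2.** Form a language $F$ with one sort $V=\mathbb C^q$. Include every signature of $\mathcal F$ with every assignment of the types $V,\bar V$ to its legs. This set is closed under conjugation. Orienting edges arbitrarily, or forgetting the types, identifies the networks and gadgets of $\mathcal F$ with those of $F$, up to scalar factors. The matrices $\rho_S$ do not depend on the types.

If $F$ is tame, then (a) holds by Proposition 4.4, and Theorem 7.1 gives a polynomial-time algorithm. Condition (a) implies (b) by Lemma 2.1(5). If $F$ is not tame, Proposition 3.3 shows that (b) fails and that some finite subset is #P-hard. ∎

**Proof of Theorem 1.** By Theorem 2, it remains to prove that (b) is equivalent to (c), and that (c) is decidable.

We use the following known theorem; see Young [Y] and also Schrijver [Sc].

> Two finite lists of real signatures on a common domain, with matching arities, give the same value on every closed instance if and only if one real orthogonal matrix carries the first list to the second.

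It follows from the first fundamental theorem for the orthogonal group, because polynomial invariants separate the orbits of a compact group. Our use of a power of $\mathcal F$ parallels the decidability proof in [DR].

For a real gadget $\psi$ with three parties, put $M=M(\psi)$. Since
$$\|M-M^{\mathsf T}\|^2=2\operatorname{tr}(MM^{\mathsf T})-2\operatorname{tr}(M^2),$$
the gadget is balanced exactly when the following two numbers are equal:
$$\operatorname{tr}(MM^{\mathsf T})=\operatorname{tr}(\rho_B\,\rho_{AB}\,\rho_{AC}\,\rho_C\,\rho_C\,\rho_{AC}\,\rho_{AB}\,\rho_B),$$
$$\operatorname{tr}(M^2)=\operatorname{tr}(\rho_B\,\rho_{AB}\,\rho_{AC}\,\rho_C\,\rho_B\,\rho_{AB}\,\rho_{AC}\,\rho_C).$$

Each is a contraction of sixteen copies of $\psi$, two for each marginal. On a given dangling edge, let $x_j,y_j$ be the indices of the two copies in the $j$th marginal. If the edge is traced out in that marginal, then $y_j=x_j$. Otherwise $y_j=x_{j'}$, where $j'$ is the cyclically next marginal that contains its party.

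The sixteen copies form the same gadget with each $f$ replaced by $\hat f$. The two traces are obtained by attaching the following unary signatures to its dangling edges.

| | edges of $A$ | edges of $B$ | edges of $C$ |
|---|---|---|---|
| $\operatorname{tr}(MM^{\mathsf T})$ | $v_{(2367)}$ | $v_{(1278)}$ | $v_{(3456)}$ |
| $\operatorname{tr}(M^2)$ | $v_{(2367)}$ | $v_{(1256)}$ | $v_{(3478)}$ |

Conversely, every closed instance built from the $\hat f$ and three extra unary labels arises in this way. Deleting the vertices with those labels leaves a gadget with three parties. An edge between two such vertices becomes a bare wire.

So (b) says that the two lists, each consisting of the $\hat f$ and one row of the table, agree on all closed instances. By the quoted theorem this is equivalent to (c).

Condition (c) asks for a real solution of finitely many polynomial equations with real algebraic coefficients. It is decidable by Tarski's theorem. ∎

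**Proof of Corollary 3.** Suppose first that $\{f\}$ satisfies (a). Write $f$ in the form (1), taking leg $1$, leg $2$ and the remaining legs as the parties.

Let $a$ be an operator on $A_x'$. Extend it by the identity on $A_x''$ and by zero outside $A_x$. Since $\alpha_x$ is invertible, applying $a$ to leg $1$ of $f$ has the same effect as applying some operator to leg $2$. By symmetry, it also has the same effect as applying that operator to leg $3$.

Given two such operators $a,a'$, move one to leg $2$ and the other to leg $3$. This shows that $aa'f=a'af$. So $\mathrm{End}(A_x')$ is commutative, and $\dim A_x'=1$.

The support of $f$ on legs $1,2$ is now $\bigoplus_xA_x\otimes B_x$. It consists of symmetric tensors, so $A_x=B_x$ is a line for every $x$. Choose an orthonormal basis of the one-leg support along these lines. In this basis, every nonzero entry of $f$ has its first two indices equal. By symmetry all its indices are equal. Hence $f=\sum_xw_x^{\otimes r}$ with pairwise orthogonal $w_x$. By Theorem 1, every $f$ not of this form gives a #P-hard problem.

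Conversely, suppose $f$ has this form, with all $w_x\neq0$. The lines $\mathbb Cw_x$ are exactly the lines $\mathbb Cw$ for which $w\otimes w$ lies in the support of $f$ on two legs. So they are algebraic, and conjugation permutes them because $f$ is real. Hence for every $x$ there is exactly one $y$ with $w_x^{\mathsf T}w_y\ne0$.

Expand every copy of $f$ in a connected instance, which may also contain unary signatures. In a nonzero term, the choice of $x$ at one copy determines the choice at all the others. There are thus at most $q$ terms to evaluate, and each is a product of inner products. ∎
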